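\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem*{Thrm}{Theorem}
\newtheorem*{ThrmA}{Theorem A}
\newtheorem*{ThrmB}{Theorem B}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Outline}{Outline}
\def\SL{\operatorname{SL}}
\def\PSL{\operatorname{PSL}}
\def\tr{\operatorname{tr}}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\HH{\mathfrak{H}}
\def\eps{\varepsilon}

\begin{document}
\title[Modular Embeddings and Length Multiplicities]{Modular Embeddings and Length Multiplicities for Fuchsian Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an upper bound for the mean multiplicity in the length spectrum of every semi-arithmetic Fuchsian group. If the group admits a modular embedding and $\Lambda$ is the sum of the Lyapunov exponents of its Galois conjugates, then for large $L$ its closed geodesics of length at most $L$, about $e^L/L$ in number, have at least $e^{L\Lambda/(\Lambda+4)}$ different lengths. The proof uses a formula for the entropy of stationary measures on products of projective lines.
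\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\noindent Let $\Gamma\subset\PSL(2,\R)$ be a lattice, acting on the upper half-plane $\HH$. By a theorem of Huber and Selberg, the number $\mathcal N(L)$ of closed geodesics of length at most $L$ on $\Gamma\backslash\HH$ is asymptotic to $e^L/L$. The number $\mathcal N'(L)$ of different lengths among them is sensitive to arithmetic. We measure the discrepancy by the \emph{multiplicity exponent}
$$\beta(\Gamma)=\limsup_{L\to\infty}\frac1L\log\frac{\mathcal N(L)}{\mathcal N'(L)}.$$
Arithmetic groups have $\beta\ge\frac12$, see \cite{LS}. Bogomolny and Schmit \cite{BS} found evidence that $\beta>0$ for some non-arithmetic Hecke groups too. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} proved $\beta>0$ for semi-arithmetic groups of arithmetic dimension two with a modular embedding; see also \cite{Zue}. They raised the problem of what happens in higher arithmetic dimension.

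These are lower bounds for multiplicities. In this article we prove an upper bound, which tends to zero at an explicit rate as the Galois conjugates of $\Gamma$ become numerous and large. Here is the simplest instance; $\varphi$ is Euler's function.

\begin{Thrm}[special case of Theorem A below]
For the Hecke triangle group $\Delta(2,q,\infty)$ and all sufficiently large $L$,
$$\mathcal N'(L)\ge e^{(1-16/\varphi(q))L}.$$
\end{Thrm}

A lattice $\Gamma$ is \emph{semi-arithmetic} \cite{SW} if its squared traces are totally real algebraic integers. A finite index subgroup then has finitely many unbounded Galois conjugate representations $\rho_1=\mathrm{id},\rho_2,\dots,\rho_r$ into $\PSL(2,\R)$, and $r$ is called the \emph{arithmetic dimension}. Each $\rho_v$ has a \emph{Lyapunov exponent} $\lambda_v\ge0$, its rate of growth along a typical geodesic, normalised so that $\lambda_1=1$; see section \ref{SecSemi}. A \emph{modular embedding} consists of holomorphic maps $F_v\colon\HH\to\HH$ equivariant for the $\rho_v$. Triangle groups and lattice Veech groups admit one; we refer to \cite{Kuc} for a survey. In that case $\lambda_v\le1$, and $\lambda_v$ is the mean factor by which $F_v$ multiplies area.

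\begin{ThrmA}
Let $\Gamma\subset\PSL(2,\R)$ be a semi-arithmetic lattice. Suppose that $\{1,\dots,r\}$ contains $m$ disjoint subsets $S$, each with $\sum_{v\in S}\lambda_v\ge1$. Then
$$\beta(\Gamma)\le\frac{2}{m+2}.$$
In particular $\beta(\Gamma)<4/(\Lambda+4)$, where $\Lambda=\sum_v\min(1,\lambda_v)$. If $\Gamma$ virtually admits a modular embedding, then $\Lambda=\lambda_1+\dots+\lambda_r$.
\end{ThrmA}

The bound involves neither the coarea nor the systole, and $\Gamma$ may or may not be cocompact. It does not settle the problem completely: we expect that $\beta(\Gamma)=0$ as soon as $\sum\lambda_v\ge2$, and we do not prove this. See Remark \ref{RemConj}.

Both Kucharczyk's rigidity theorem \cite{Kuc} and the theorem of \cite{BCDT} use that the conjugates of a trace are small, which follows from the Schwarz Lemma. Theorem A uses that they are typically not too small. Earlier work on trace sets mostly concerns the borderline with arithmetic groups, namely the conjectures of Sarnak and Schmutz and their variants \cite{GL,Hao,Bog}, or else generic surfaces \cite{Hao}.

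Theorem A will be proved in section \ref{SecTrace}. The idea is that if many words in $\Gamma$ have the same trace, then the information which distinguishes them can be made to reappear in the digits of a slightly modified trace, once for each of the $m$ sets $S$. For this we need to know that each $S$ can read the letters of a word. That is the content of the following result, whose terms are defined in sections \ref{SecPos} and \ref{SecStat}.

\begin{ThrmB}
Consider a random walk on $\SL(2,\R)^r$ given by a positive system, with entropy $h$ and contraction rates $\chi_1,\dots,\chi_r$. For $S\subseteq\{1,\dots,r\}$ the Furstenberg entropy of its stationary measure on $\mathbb P^1(\R)^S$ is
$$h_S=\min\Big(h,\ \sum_{v\in S}\chi_v\Big).$$
\end{ThrmB}

For $|S|=1$ this follows from a theorem of Hochman and Solomyak \cite{HS}. Our proof follows Hochman's method \cite{Hoc} and, like Rapaport's work on diagonal self-affine measures \cite{Rap}, proceeds by induction on the set of coordinates. Comparing two nearby linear functionals, as we do in section \ref{SecTrace}, is an idea familiar from the projection theorems of Orponen \cite{Orp} and Wu \cite{Wu}. The additional device in both of our proofs is to insert a word which shifts the scales at one Galois conjugate relative to all the others.

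\begin{Outline}
Section 2 introduces the Lyapunov exponents. In section 3 we extract from $\Gamma$ a free semigroup of positive matrices with almost the same growth. Section 4 contains the facts about entropy that we need. Theorem B is proved in section 5 and Theorem A in section 6. Section 7 treats the Hecke groups, and section 8 discusses what remains open.
\end{Outline}

\section{Semi-Arithmetic Groups and their Lyapunov Exponents}\label{SecSemi}

\noindent Let $\Gamma$ be a semi-arithmetic lattice. Passing to a finite index subgroup can only decrease $\mathcal N'(L)$. We therefore assume that $\Gamma$ is torsion-free and that its trace field $k$ equals its invariant trace field. Let $\sigma_1=\mathrm{id},\dots,\sigma_r$ be the real embeddings of $k$ at which the quaternion algebra of $\Gamma$ splits. We call $v\in V=\{1,\dots,r\}$ a \emph{place}. Splitting the algebra over the real algebraic numbers gives injective homomorphisms $\rho_v\colon\Gamma\to\PSL(2,\R)$ with algebraic entries and $\tr^2\rho_v(\gamma)=\sigma_v(\tr^2\gamma)$. The image of $\Gamma$ in $\PSL(2,\R)^r$ is Zariski-dense, see \cite[proof of Proposition 4.4]{Kuc}.

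\begin{Lemma}\label{Goursat}
Suppose a subsemigroup of $\Gamma$ generates a non-elementary group and contains an element $\gamma$ for which the numbers $\sigma_v(\tr^2\gamma)$ are distinct. Then it is Zariski-dense in $\PSL(2,\R)^r$.
\end{Lemma}
\begin{proof}
Its Zariski closure is an algebraic group mapping onto each factor. By Goursat's Lemma it is the whole product unless two coordinates differ by an automorphism of the algebraic group $\operatorname{PGL}(2)$. Such automorphisms preserve $\tr^2$.
\end{proof}

Since $\rho_v$ sends parabolic elements to parabolic elements, there is a Lipschitz map $F_v\colon\HH\to\HH$ equivariant for $\rho_v$. By the subadditive ergodic theorem there is a number $\lambda_v$ with
\begin{equation}\label{Lyap}
d\big(F_v(c(0)),F_v(c(t))\big)/t\longrightarrow\lambda_v\qquad(t\to\infty)
\end{equation}
for almost every geodesic ray $c$ of unit speed. Property \eqref{Lyap} depends only on the endpoint of $c$, so it holds in almost every direction at every point. The number $\lambda_v$ is independent of $F_v$ and unchanged on passing to finite index subgroups. Clearly $\lambda_1=1$.

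We write $\|g\|$ for the sum of the absolute values of the entries of a matrix $g$. Thus $d(i,gi)=2\log\|g\|+O(1)$ for $g\in\SL(2,\R)$.

\begin{Lemma}\label{Many}
There is $c>0$ such that for every $\delta>0$ and all large $t$, at least $ce^t$ elements $\gamma\in\Gamma$ satisfy
$$2\log\|\rho_1(\gamma)\|=t+O(1),\qquad \big|2\log\|\rho_v(\gamma)\|-\lambda_vt\big|\le\delta t\quad(v\in V).$$
\end{Lemma}
\begin{proof}
Choose a compact $K\subset\HH$ whose image has nine tenths of the area of $\Gamma\backslash\HH$. For large $t$, the rays which start in $K$, lie in $\Gamma K$ at time $t$, and satisfy \eqref{Lyap} at that time up to $\delta/2$ for all $v$, have Liouville measure bounded below. Those lying in one given translate $\gamma K$ at time $t$ have measure $O(e^{-t})$. Every $\gamma$ that occurs has the stated properties.
\end{proof}

The next formula is well known, compare \cite[Theorem 8.2]{BM}. Norms of derivatives refer to the hyperbolic metric.

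\begin{Proposition}\label{Area}
If $F_v$ is holomorphic, then $\lambda_v$ is the mean value of $\|F_v'\|^2$ on $\Gamma\backslash\HH$. In particular $\lambda_v\le1$.
\end{Proposition}
\begin{proof}
By the Schwarz Lemma $\|F_v'\|\le1$. The function $\psi(z)=2\log\cosh\frac12d(i,z)$ equals $d(i,z)+O(1)$ and has Laplacian $1$, so $\psi\circ F_v$ has Laplacian $\|F_v'\|^2$. Let $a(t)$ be the mean of $\psi\circ F_v$ on the circle of radius $t$ about $i$. Then $a(t)/t\to\lambda_v$ by dominated convergence. By Green's formula, $a'(t)$ is $\tanh(t/2)$ times the mean of $\|F_v'\|^2$ on the disc of radius $t$. These discs equidistribute in $\Gamma\backslash\HH$.
\end{proof}

\section{Positive Systems}\label{SecPos}

\begin{Definition}
A \emph{positive system} is a finite set $\mathcal A\subset\SL(2,\R)^r$ of \emph{letters} $a=(a_v)_{v\in V}$, with a probability measure $\mu$ of full support, such that
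\begin{enumerate}
\item the entries of all $a_v$ are positive algebraic numbers;
\item for each $v$, different words $p$ in $\mathcal A$ give different matrices $p_v$;
\item the semigroup generated by $\mathcal A$ is Zariski-dense.
\end{enumerate}
Let $g_1,g_2,\dots$ be independent letters with law $\mu$. The \emph{entropy} and the \emph{contraction rates} of the system are
$$h=-\sum_a\mu(a)\log\mu(a),\qquad\chi_v=\lim_{n\to\infty}\tfrac2n\,\E\log\|(g_1\cdots g_n)_v\|>0 .$$
We put $\chi_S=\sum_{v\in S}\chi_v$. The \emph{depth} of a word $p$ at $v$ is $d_v(p)=2\log\|p_v\|/\chi_v$.
\end{Definition}

Transposing all letters gives a positive system with the same $h$ and $\chi_v$. We identify $z\in[0,1]$ with the line through $(z,1-z)^{\mathsf T}$, so that words act on $[0,1]^V$ by M\"obius transformations.

The entries of a non-empty word $p_v$ are all comparable to $\|p_v\|$. Hence
\begin{equation}\label{Distortion}
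d_v(pq)=d_v(p)+d_v(q)+O(1),\qquad p_v'(z)\asymp e^{-\chi_vd_v(p)},
\end{equation}
the latter on a fixed neighbourhood of $[0,1]$. Changing one letter of a word changes its depth by $O(1)$. So $d_v(g_1\cdots g_n)$ has variance $O(n)$, and its mean is $n+O(1)$ by \eqref{Distortion}. Thus
\begin{equation}\label{LLN}
\E\,|d_v(g_1\cdots g_n)-n|=O(\sqrt n).
\end{equation}

Zariski density is used mainly through the central limit theorem for Cartan projections in real semisimple groups, see \cite[section 4]{BQ}. In our setting it reads as follows.

\begin{Theorem}\label{CLT}
The vector $\big((d_v(g_1\cdots g_n)-n)/\sqrt n\big)_{v\in V}$ converges in law to a non-degenerate Gaussian on $\R^r$.
\end{Theorem}

We now construct positive systems in $\Gamma$, in the manner of \cite{AMS}.

\begin{Proposition}\label{Extract}
Let $\eps>0$. After conjugating the $\rho_v$ there is a positive system, whose letters are lifts of tuples $(\rho_v(\gamma))_v$ with $\gamma\in\Gamma$, such that $h\ge(1-\eps)\chi_1$, and $\chi_S\ge h$ whenever $\sum_{v\in S}\lambda_v\ge1$.
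\end{Proposition}
\begin{proof}
By Zariski density some $\gamma_0\in\Gamma$ is hyperbolic at all places \cite{BL}. Conjugate by algebraic matrices so that each $\rho_v(\gamma_0)$ has attracting eigenvector $e=(1,1)^{\mathsf T}$ and repelling eigenvector $(1,-1)^{\mathsf T}$. Call $\gamma$ \emph{balanced} if each $\rho_v(\gamma)$ has a lift with positive entries which differ by factors of at most $2$. If
\begin{equation}\label{Transverse}
|e^{\mathsf T}\rho_v(\gamma)e|\ge c\|\rho_v(\gamma)\|\quad\text{for all }v,
\end{equation}
then $\gamma_0^N\gamma\gamma_0^N$ is balanced for $N\ge N(c)$. Let $\Sigma$ be the semigroup generated by the balanced elements. Its Zariski closure is a group containing every $\gamma$ which satisfies \eqref{Transverse} for some $c>0$. So $\Sigma$ is Zariski-dense. Entries of elements of $\Sigma$ differ by factors of at most $4$, so $\log\|\rho_v(\cdot)\|$ is additive on $\Sigma$ up to an absolute constant.

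For non-zero matrices $M_1,\dots,M_r$, Zariski density provides $\alpha,\alpha'\in\Gamma$ with $e^{\mathsf T}\rho_v(\alpha)M_v\rho_v(\alpha')e\ne0$ for all $v$. By compactness there are $c>0$ and a finite set of pairs $(\alpha,\alpha')$ such that, for every $\gamma$, some $\alpha\gamma\alpha'$ satisfies \eqref{Transverse}. Hence Lemma \ref{Many} remains true, with other constants, if we only count balanced elements.

For these elements the intervals $\rho_1(\gamma)[0,1]$ have length $\asymp e^{-t}$. If the intervals of $\gamma$ and $\gamma'$ meet, then $\rho_1(\gamma^{-1}\gamma')$ is bounded. As $\Gamma$ is discrete, we can for large $t$ select $\lfloor e^{(1-3r\delta)t}\rfloor$ of the elements with disjoint intervals. Replace one of them, $\gamma$, by $\gamma s$, where $s\in\Sigma$ is such that the $\sigma_v(\tr^2\gamma s)$ are distinct. The intervals are still disjoint, so we have free generators of a free semigroup. It is Zariski-dense by Lemma \ref{Goursat}.

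Give $\gamma s$ a very small probability and the other letters equal probabilities. For large $t$ we obtain
$$h=(1-3r\delta)t+O(1),\qquad\chi_1=t+O(1),\qquad\chi_v\ge(\lambda_v-2\delta)t.$$
It remains to take $\delta$ small.
\end{proof}

\section{Entropy}

\noindent We write $H$ for Shannon entropy and $I$ for mutual information. Fix a positive system. For a real random variable $Z_v$ attached to the place $v$, its \emph{digits to depth $t$} are
$$[Z_v]_t=\lfloor e^{\chi_vt}Z_v\rfloor .$$
For tuples this is understood coordinate-wise.

An integer-valued random variable $\kappa$ has entropy at most $2\E\log(1+|\kappa|)+O(1)$. This gives the following principle, which we use constantly together with \eqref{Distortion} and \eqref{LLN}:
\begin{equation}\label{Principle}
\begin{gathered}
\text{if $Z'$ is a function of some data $\mathcal F$ and $|Z_v-Z'|\le e^{R-\chi_vt}$,}\\
\text{where $R\ge0$ is random, then }H([Z_v]_t\mid\mathcal F)=O(1+\E R).
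\end{gathered}
\end{equation}

We also need a conditional form of Hochman's inverse theorem \cite{Hoc}, for which we give a direct proof. Here $A^{(i)}=\lfloor2^iA\rfloor$.

\begin{Lemma}\label{Inverse}
For $\kappa>0$ and an integer $K\ge5$ there is $\delta>0$ such that the following holds for all large $N$. Let $A,B$ be bounded real random variables and $Z$ a discrete one, with $B$ independent of $(A,Z)$. Suppose that $|B|\le2^{\delta N}$, that $H(B^{(N)})\ge\kappa N$, and that
$$H\big((A+B)^{(N)}\mid Z\big)\le H\big(A^{(N)}\mid Z\big)+\delta N .$$
Then at least $\kappa N/5$ integers $i\in[K,N]$ satisfy
$$H\big(A^{(i)}\mid A^{(i-K)},Z\big)\ge(K-5)\log2 .$$
\end{Lemma}
\begin{proof}
Put $s=\lceil6/\kappa\rceil$, $M=K+s+2$ and $Y=(A+B)^{(N)}$. If $\delta\le\kappa/4$, then
$$\sum_{0\le i<N}H(B^{(i+s)}\mid B^{(i)})\ge\tfrac23s\kappa N.$$
Each term is at most $s$, so at least $\kappa N/3$ terms are at least $2$. By independence,
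$$I(B;Y,Z)=H(Y\mid Z)-H(Y\mid Z,B)\le\delta N+\log2 .$$
The chain rule therefore gives $\sum_{0\le i<N}I(B^{(i+M)};Y,Z\mid B^{(i)})\le2M\delta N$. Hence at least $\kappa N/5$ integers $i\in[K,N-M]$ satisfy
$$H(B^{(i+s)}\mid B^{(i)})\ge2,\qquad I(B^{(i+M)};Y,Z\mid B^{(i)})\le24M\delta/\kappa .$$

Fix such an $i$. Let $B,B'$ be conditionally independent copies given $B^{(i)}$, and let $p$ be the probability that $|B-B'|\ge2^{-i-s}$. Then
$$2\le H(B^{(i+s)}\mid B^{(i)},B')\le\log6+ps\log2,$$
so $p\ge1/(5s)$. Put $\eta=2^{-K-s}/K$. If $\delta$ is small enough, Pinsker's inequality now provides two values of $B$, with difference $b\in[2^{-i-s},2^{-i}]$, such that the laws of $(Y,Z)$ given the two corresponding values of $B^{(i+M)}$ are within $\eta$ in total variation. Under either condition $(A,Z)$ has its original law. So there is a coupling of two copies $(A_0,Z_0)$, $(A_1,Z_1)$ of $(A,Z)$ in which, with probability at least $1-\eta$,
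$$Z_1=Z_0,\qquad|A_1-A_0-b|\le2^{2-i-M}.$$

Iterate this coupling to get a stationary Markov chain $(A_k,Z_k)_{0\le k<T}$, where $T=\lceil2^{K-i}/b\rceil\le2^{K+s}$. With probability at least $1-1/K$ we have $Z_k=Z_0$ and $|A_k-A_0-kb|\le2^{-i}$ for all $k$. Choose $k$ uniformly and independently of the chain, so that $(A_k,Z_k)$ has the law of $(A,Z)$. Given a chain with the property just stated, $Z_k$ is constant, $A_k^{(i-K)}$ takes at most four values, and each value of $A_k^{(i)}$ has probability at most $2^{2-K}$. Conditioning on the chain gives
$$H(A^{(i)}\mid A^{(i-K)},Z)\ge(1-1/K)(K-4)\log2\ge(K-5)\log 2.\qedhere$$
\end{proof}

\section{Stationary Measures on Products of Lines}\label{SecStat}

\noindent Fix a positive system and let $X=\lim g_1\cdots g_n(0)\in[0,1]^V$. The law of $X_S=(X_v)_{v\in S}$ is the stationary measure. Its \emph{Furstenberg entropy} is $h_S=I(g_1;X_S)\le h$. By the chain rule, $I(g_1\cdots g_\ell;X_S)=\ell h_S$. No $X_v$ has atoms, since the heaviest atoms would form a finite invariant set.

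The following lemma is a simple form of dimension conservation, compare \cite{LL}.

\begin{Lemma}\label{Conserve}
Let $S,S'\subseteq V$ be disjoint, where $S'$ may be empty. Put $\phi(t)=H([X_S]_t\mid X_{S'})$ and $D=h_{S\cup S'}-h_{S'}$. For every integer $\ell\ge1$,
\begin{align*}
\phi(t+\ell)-\phi(t)&\le D\ell+O(\sqrt\ell)\quad\text{for all }t\ge0,\\
\phi(t+\ell)-\phi(t)&\ge D\ell-O(\sqrt\ell)\quad\text{for all }t\ge t_0(\ell).
\end{align*}
In particular $\phi(t)/t\to D$, and hence $D\le\chi_S$.
\end{Lemma}
\begin{proof}
Write $X=g\tilde X$ with $g=g_1\cdots g_\ell$, so that $\tilde X$ is a copy of $X$ independent of $g$. Then
$$\phi(t+\ell)=I(g;[X_S]_{t+\ell}\mid X_{S'})+H([X_S]_{t+\ell}\mid g,\tilde X_{S'}).$$
The first term is at most $I(g;X_S\mid X_{S'})=D\ell$ and tends to this value as $t\to\infty$. The second is $\phi(t)+O(\sqrt\ell)$ by \eqref{Principle}.
\end{proof}

\begin{Proposition}\label{Key}
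If $S\ne\emptyset$ and $h_S<h$, then $h_S=h_{S\smallsetminus\{v\}}+\chi_v$ for some $v\in S$.
\end{Proposition}
\begin{proof}
We forget the places outside $S$, and write $X=X_S$ and $\nu$ for its law. Put $D_v=h_S-h_{S\smallsetminus\{v\}}$, and suppose that $D_v<\chi_v$ for all $v$. Let $\eps>0$ be small, let $n$ be large in terms of $\eps$, and put
$$\ell=\lfloor\eps n\rfloor,\qquad w=\lceil\eps^{-2}\sqrt n\,\rceil .$$
Implied constants and the positive constants $\kappa_i$ do not depend on $\eps$ or $n$. Let $g$ be a random word of length $n$, independent of $X$.

\emph{Step 1: words which shift the scales.} We claim that for each $v\in S$ there are three words $q$ of length $\ell$ satisfying
\begin{gather}
\ell/2\le d_v(q)\le2\ell,\qquad d_u(q)\le d_v(q)-w\quad(u\ne v),\label{Shift}\\
I(g;gqX)\le h_Sn+O(\eps n),\label{Info}
\end{gather}
whose points $q_v(0)$ are at mutual distance at least some $c(\eps)>0$.

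Choose $q$ at random. By Theorem \ref{CLT} the probability of \eqref{Shift} is bounded below in terms of $\eps$. The left side of \eqref{Info} is at most the mean over $g$ of the relative entropy of $gq\nu$ with respect to $\nu$. This mean is the conditional expectation, given $g_{n+1}\cdots g_{n+\ell}=q$, of
$$\log\frac{d(g_1\cdots g_{n+\ell}\,\nu)}{d\nu}\Big(\lim_{k\to\infty}g_1\cdots g_k(0)\Big).$$
The last expression is a Birkhoff sum over the Bernoulli shift, of an integrable function with mean $h_S$. By the mean ergodic theorem, \eqref{Info} holds with probability tending to one. Finally $q_v(0)$ converges in law to $X_v$, which has no atoms. The claim follows. Let $Q$ be the set of all the words chosen.

\emph{Step 2: choice of a window.} Put $P_v=(g_v(0),g_v(\frac12),g_v(1))$ and $P=(P_v)_{v\in S}$. Let $C_j$ be the list of all $[P]_{n+iw}$ with $0\le i\le j$. Different words have different $P$, and the coordinates of $P$ lie in a fixed number field and have logarithmic height $O(n)$. By Liouville's inequality, $C_J$ determines $g$ for some $J\asymp n/w$. By \eqref{Principle} and Lemma \ref{Conserve},
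$$H(C_0)=h_Sn+o(n),\qquad H(C_0\mid gqX)=O(\sqrt n).$$
Together with \eqref{Info} and the chain rule this gives
\begin{gather*}
\sum_{j<J}H(C_{j+1}\mid C_j)=(h-h_S)n+o(n),\\
\sum_{j<J}\sum_{q\in Q}I(C_{j+1};gqX\mid C_j)=\sum_{q\in Q}I(g;gqX\mid C_0)=O(\eps n).
\end{gather*}

Choose $j<J$ uniformly and a value of $C_j$ according to its law. Given that value, the entropy of $C_{j+1}$ is always $O(w)$. So it is at least $\kappa_1w$ with probability at least $\kappa_2$. Each of the following properties fails with probability $O(\sqrt\eps)$:
\begin{enumerate}
\item[(a)] $jw\ge3\ell$;
\item[(b)] some word $g^\circ$ with this value of $C_j$ has $|d_u(g^\circ)-n|\le\eps w$ for all $u$;
\item[(c)] given this value, $I(C_{j+1};gqX)\le\sqrt\eps\,w$ for all $q\in Q$.
\end{enumerate}
For small $\eps$ we may thus fix $j$ and a value of $C_j$ with all these properties. \emph{From now on $g$ is conditioned on this value.} There is a place $v$ with $H([P_v]_{n+(j+1)w})\ge\kappa_1w/r$.

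\emph{Step 3: linearisation.} Put $f=(g^\circ)^{-1}g$. By (b) and \eqref{Distortion}, $f_u$ moves each of $0,\frac12,1$ by $O(e^{-\chi_u(j-\eps)w})$. As it is a M\"obius transformation,
\begin{equation}\label{Near}
\|f_u-\mathrm{id}\|_{C^1[0,1]}=O(e^{-\chi_u(j-\eps)w}).
\end{equation}
In the same way $C_{j+1}$ determines $f_v$ on $[0,1]$ up to $O(e^{-\chi_v(j+1-\eps)w})$. Conversely, the values of $f_v$ at the three points of Step 1, taken to depth $(j+1)w$, determine $[P_v]_{n+(j+1)w}$ up to entropy $O(\eps w)$. So for one of the three words $q$ attached to $v$, the displacement $b=f_v(q_v(0))-q_v(0)$ satisfies
\begin{equation}\label{Hb}
H([b]_{(j+1)w})\ge\kappa_3w ,
\end{equation}
where digits are taken at the place $v$.

Put $U=qX$, $Z=[U]_{jw}$ and $Y=f(U)$. Then $b$ is independent of $U$, and $Y$ is a function of $gqX$. By (c),
$$H([Y_v]_{(j+1)w}\mid[Y]_{jw})\le H([Y_v]_{(j+1)w}\mid[Y]_{jw},C_{j+1})+\sqrt\eps\,w .$$
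By \eqref{Near} we may replace $[Y]_{jw}$ by $Z$ at a cost of $O(\eps w)$. The interval $q_v[0,1]$ has length $O(e^{-\chi_v\ell/2})$, and $\ell\ge4w$. Hence \eqref{Near} also gives $Y_v=U_v+b+O(e^{-\chi_v(j+1)w})$. Since $C_{j+1}$ determines $b$ up to $O(e^{-\chi_v(j+1-\eps)w})$, we obtain
\begin{equation}\label{Absorb}
H([U_v+b]_{(j+1)w}\mid Z)\le H([U_v]_{(j+1)w}\mid Z)+O(\sqrt\eps\,w).
\end{equation}

\emph{Step 4: the entropy of $U_v$ in the window.} Put $S'=S\smallsetminus\{v\}$ and $t=jw-d_v(q)$, so that $\ell\le t=O(n)$. By \eqref{Shift}, $Z$ determines $[X_v]_t$ and $[X_{S'}]_{t+w}$ up to bounded entropy. Therefore
$$H([U_v]_{(j+1)w}\mid Z)\le H([X]_{t+w}\mid[X]_t)-H([X_{S'}]_{t+w}\mid[X]_t)+O(1).$$
The first entropy on the right is at most $h_Sw+O(\sqrt w)$ by Lemma \ref{Conserve}. Conditioning on the first $\lfloor t\rfloor$ letters of $X$ shows that the second is at least
$$H([X_{S'}]_w)-O(\sqrt n)\ge h_{S'}w-O(\eps w).$$
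Thus
\begin{equation}\label{Upper}
H([U_v]_{(j+1)w}\mid Z)\le D_vw+O(\eps w).
\end{equation}

\emph{Step 5: the contradiction.} Put
$$A=e^{\chi_vjw}U_v,\qquad B=e^{\chi_vjw}b,\qquad N=\lfloor\chi_vw/\log2\rfloor,\qquad\theta=D_v/\chi_v<1.$$
For a fixed integer $K$ let $e_i=H(A^{(i)}\mid A^{(i-K)},Z)/\log2$. By \eqref{Upper},
$$\sum_{i=K}^Ne_i\le KN(\theta+O(\eps)).$$
On the other hand $Z$ is a function of $A^{(i-K)}$ and $X_{S'}$. Since $t\ge\ell$, the lower bound of Lemma \ref{Conserve}, applied to $\{v\}$ and $S'$, gives $e_i\ge\theta K-O(\sqrt K)$ for every $i$ once $n$ is large.

By \eqref{Near}, \eqref{Hb} and \eqref{Absorb}, Lemma \ref{Inverse} applies if $\eps$ is small in terms of $K$. It gives $e_i\ge K-5$ for at least $\kappa_4N$ indices, where $\kappa_4$ does not depend on $K$. Comparing the bounds for $\sum e_i$ we find, for large $n$,
$$\kappa_4(1-\theta)\le O(K^{-1/2})+O(\eps).$$
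There are only finitely many possibilities for $\theta$. So this is false if we choose first $K$ large and then $\eps$ small.
\end{proof}

\begin{proof}[Proof of Theorem B]
We know that $h_S\le\min(h,\chi_S)$. If $h_S<h$, the same holds for all subsets of $S$. Proposition \ref{Key} and induction on $|S|$ then give $h_S=\chi_S$.
\end{proof}

\begin{Corollary}\label{Read}
If $\chi_S\ge h$, then $H(g_1\cdots g_t\mid[X_S]_t)=o(t)$.
\end{Corollary}
\begin{proof}
The word has entropy $ht$ and determines $[X_S]_t$ up to entropy $O(\sqrt t)$. By Theorem B and Lemma \ref{Conserve}, $H([X_S]_t)=ht+o(t)$.
\end{proof}

\section{The Entropy of the Trace}\label{SecTrace}

\begin{Proposition}\label{Trace}
Consider a positive system with disjoint sets $S_1,\dots,S_m\subseteq V$ satisfying $\chi_{S_i}\ge h$. Fix an integer $J\ge1$, let $w\to\infty$ through the integers, and let $x$ be a random word of length $n=2Jw$. Then there is a word $y$ of length at most $Cw$, with $C$ independent of $J$, such that $\tau^y=(\log\tr x_vy_v)_{v\in V}$ satisfies
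$$H(\tau^y)\ge\frac m{m+2}\,hn-o(n).$$
\end{Proposition}
\begin{proof}
\emph{Step 1: a cube of words.} By Theorem \ref{CLT} and \eqref{Distortion}, for each $v$ there is a word $p$ such that $d_u(p^k)-d_v(p^k)$ grows linearly in $k$ for all $u\ne v$. Also $d_v(p^k)$ tends to infinity in bounded steps. Taking suitable powers, we find successively words $q_1,\dots,q_r$ of length $O(w)$ and bounded integers $k_v\ge0$ with
\begin{equation}\label{Lags}
d_v(q_1\cdots q_v)=k_vw+O(1),\qquad d_u(q_1\cdots q_v)\ge(k_v+1)w\quad(u\ne v).
\end{equation}
In this step subscripts on words are labels rather than coordinates. Choose a word $z$ of length $O(w)$ with $d_u(z)\ge(k_v+1)w$ for all $u,v$.

For each $v$ fix a pair of words which, at the place $v$, map $[0,1]$ to disjoint intervals, and whose transposes do the same. High powers of two words without common fixed points at $v$ will do. Let $\mathcal Y$ be the set of the $2^{2r}$ expressions
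$$y=q_1a_1\,q_2a_2\cdots q_ra_r\;z\;b_rq_r\cdots b_2q_2\,b_1q_1,$$
where $a_v$ and $b_v$ run through the $v$-th pair. Let $\bar H$ be the mean of $H(\tau^y)$ over $\mathcal Y$. We prove the bound for $\bar H$.

\emph{Step 2: splitting the entropy.} For $y\in\mathcal Y$, $v\in V$ and $i\ge0$ put
$$s(y,v,i)=H\big([\tau_v^y]_{(i+1)w}\ \big|\ [\tau^y_v]_{iw},\ ([\tau^y_u]_{(i+1)w})_{u\ne v}\big).$$
By the chain rule, $\sum_vs(y,v,i)\le H([\tau^y]_{(i+1)w})-H([\tau^y]_{iw})+O(1)$. Summing over $0\le i<J+\max k_v$ gives
\begin{equation}\label{Split}
\sum_{v\in V}\sum_{j=0}^{J-1}s(y,v,j+k_v)\le H(\tau^y)+o(n).
\end{equation}

\emph{Step 3: changing one factor.} Let $\Omega_j^-$ and $\Omega_j^+$ be the first and the last $jw$ letters of $x$, and put $\Omega_j=(\Omega_j^-,\Omega_j^+)$. Put $\eta_v=x_v^{\mathsf T}(0)$. Let $y'$ arise from $y\in\mathcal Y$ by exchanging $a_v$ for the other member of its pair. We claim that for $0\le j<J$,
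\begin{equation}\label{Inject}
s(y',v,j+k_v)\ge H\big([\eta_v]_{(j+1)w}\mid\tau^y,\Omega_j\big)-o(n).
\end{equation}

Write $y=qap$ and $y'=qa'p$, where $a,a'$ are the exchanged words, and put $G=pxq$. The two traces are then those of $Ga$ and $Ga'$. At each place $u$, put $\xi=G_u(0)$ and $\zeta=G_u^{\mathsf T}(0)$. Since $\det G_u=1$,
$$G_u/\|G_u\|=(\xi,1-\xi)^{\mathsf T}(\zeta,1-\zeta)+O(\|G_u\|^{-2}).$$
Consequently
\begin{equation}\label{Diff}
\begin{gathered}
\tau^{y'}_u-\tau^y_u=\psi_u(\xi,\zeta)+O(\|G_u\|^{-2}),\\
\psi_u(\xi,\zeta)=\log\frac{(\zeta,1-\zeta)\,a_u'\,(\xi,1-\xi)^{\mathsf T}}{(\zeta,1-\zeta)\,a_u\,(\xi,1-\xi)^{\mathsf T}} .
\end{gathered}
\end{equation}
The functions $\psi_u$ are Lipschitz on $[0,1]^2$. Moreover $|\partial\psi_v/\partial\zeta|$ is bounded below, because $a$ and $a'$ have disjoint images at $v$.

We say that some data \emph{know} a quantity to depth $t$ if \eqref{Principle} applies with $\E R=O(\sqrt n)$. Put $i=j+k_v$. The word $G$ begins with $p\,\Omega_j^-$, and $p$ contains $z$. So $\Omega_j$ knows $\xi$ to depth $(i+1)w$ at every place. The word $G$ ends with $\Omega_j^+q$. So by \eqref{Lags}, $\Omega_j$ knows $\zeta$ to depth $iw$ at $v$, and to depth $(i+1)w$ at all other places. The error term in \eqref{Diff} is negligible at these depths. Thus $(\tau^y,\Omega_j)$ determines, up to entropy $o(n)$, everything on which $s(y',v,i)$ is conditioned. Hence
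$$s(y',v,i)\ge H\big([\tau^{y'}_v]_{(i+1)w}\mid\tau^y,\Omega_j\big)-o(n).$$

Now suppose we are given $\tau^y$, $\Omega_j$ and $[\tau_v^{y'}]_{(i+1)w}$. Solving \eqref{Diff} at $v$, we know $\zeta$ to depth $(i+1)w$. But $\zeta=q_v^{\mathsf T}\big(\eta_v+O(\|x_v\|^{-2})\big)$, where $q_v$ is now the $v$-th coordinate of $q$, and $d_v(q)=k_vw+O(1)$. So we know $\eta_v$ to depth $(j+1)w$. This proves \eqref{Inject}.

\emph{Step 4: summation.} By Corollary \ref{Read} for the transposed system, each of the $m$ tuples $[\eta_{S_1}]_{(j+1)w},\dots,[\eta_{S_m}]_{(j+1)w}$ determines $\Omega^+_{j+1}$ up to entropy $o(n)$. Hence for every $y$,
$$\sum_{v\in V}H\big([\eta_v]_{(j+1)w}\mid\tau^y,\Omega_j\big)\ge m\,H(\Omega_{j+1}^+\mid\tau^y,\Omega_j)-o(n).$$
For each $v$ the map $y\mapsto y'$ is a bijection of $\mathcal Y$. Averaging \eqref{Split} and \eqref{Inject} over $\mathcal Y$ therefore gives
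$$\bar H\ge\frac m{|\mathcal Y|}\sum_{y\in\mathcal Y}\sum_{j=0}^{J-1}H(\Omega_{j+1}^+\mid\tau^y,\Omega_j)-o(n).$$
Exchanging $b_v$ instead of $a_v$, and transposing, gives the same inequality with $\Omega^-_{j+1}$ in place of $\Omega^+_{j+1}$. We add the two. Since $\Omega_0$ is trivial and $\Omega_J$ determines $x$,
$$\sum_{j=0}^{J-1}H(\Omega_{j+1}\mid\tau^y,\Omega_j)=H(x\mid\tau^y)=hn-H(\tau^y).$$
We obtain $2\bar H\ge m(hn-\bar H)-o(n)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $\eps>0$ and take the positive system of Proposition \ref{Extract}. Apply Proposition \ref{Trace} with $J$ large. The words $xy$ represent hyperbolic elements of $\Gamma$. By \eqref{LLN}, and since $y$ has length at most $Cn/2J$, their translation lengths are at most $(1+\eps)\chi_1n$ outside an event of probability $o(1)$. As there are only $e^{O(n)}$ words $x$, discarding that event changes $H(\tau^y)$ by $o(n)$.

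The length determines the squared trace, hence its Galois conjugates, hence $\tau^y$. Entropy is at most the logarithm of the number of values. So for $n\in2J\mathbb N$,
$$\log\mathcal N'\big((1+\eps)\chi_1n\big)\ge\frac m{m+2}(1-\eps)\chi_1n-o(n).$$
Since $\mathcal N'$ is monotone and $\eps$ is arbitrary, $\liminf L^{-1}\log\mathcal N'(L)\ge m/(m+2)$. This says $\beta(\Gamma)\le2/(m+2)$.

For the second assertion give $v$ the weight $\min(1,\lambda_v)$ and take $S_1=\{1\}$. Form further sets by adding unused places one at a time, closing a set as soon as its weight reaches $1$. Each such set has weight less than $2$, and the remainder has weight less than $1$. If we obtain $m$ sets in all, then $\Lambda<1+2(m-1)+1=2m$. Hence $2/(m+2)<4/(\Lambda+4)$. The last assertion follows from Proposition \ref{Area}.
\end{proof}

\section{An Example}

\noindent The Hecke group $\Delta(2,q,\infty)$ has invariant trace field $\mathbb Q(\cos2\pi/q)$. The embeddings of this field correspond to the integers $1\le k<q/2$ prime to $q$. The $k$-th component of the modular embedding of Cohen and Wolfart \cite{CW} maps the triangle with angles $(\pi/2,\pi/q,0)$ conformally onto the triangle with angles $(\pi/2,k\pi/q,0)$, and is extended by reflection. By Proposition \ref{Area} its exponent is the ratio of the two areas:
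$$\lambda_k=\frac{q-2k}{q-2}\ge1-\frac{2k}q .$$

Let $f(x)=1-2\operatorname{dist}(x,\mathbb Z)$. The sum of $f(k/d)$ over all $k\bmod d$ is $d/2$ for even $d$ and $d/2+1/(2d)$ for odd $d$. By M\"obius inversion, with $\mu$ now denoting the M\"obius function,
$$2\Lambda\ge\sum_{k\in(\mathbb Z/q)^\times}f(k/q)=\frac{\varphi(q)}2+\frac12\sum_{d\mid q,\ d\text{ odd}}\frac{\mu(q/d)}d\ge\frac{\varphi(q)-1}2 .$$
Here the sum over $d$ is $0$ or $\pm\frac1{q'}\prod_{p\mid q'}(p-1)$, where $q'$ is the odd part of $q$. Theorem A gives
$$\beta(\Delta(2,q,\infty))<\frac{16}{\varphi(q)+15},$$
which proves the special case stated in the introduction. The same bound holds for every commensurable lattice, in particular for the Veech groups of the corresponding regular polygons.

\section{Concluding Remarks}

\begin{Remark}\label{RemConj}
The trace of a typical closed geodesic of length $L$ is an algebraic integer whose unbounded conjugates have size about $e^{\lambda_vL/2}$. There are about $e^{L\sum\lambda_v/2}$ such integers, and this is the kind of count on which \cite{BS} is based. It forces coincidences of lengths when $\sum\lambda_v<2$. We conjecture that there is no other source of exponential multiplicities, so that $\beta(\Gamma)>0$ exactly when $\sum\lambda_v<2$. Theorem A confirms this only up to an error $O(1/\Lambda)$. The method has a definite limit: inequality \eqref{Inject} gives nothing once the trace and the two ends $\Omega_j$ together determine the word.
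\end{Remark}

\begin{Remark}
Let $\Gamma$ uniformise a closed surface of genus $g$, satisfy the assumptions of section \ref{SecSemi} and admit a modular embedding. The integral of $\|F_v'\|^2$ over the surface is $2\pi$ times the absolute value of the Euler number of $\rho_v$. It is not zero, as $F_v$ is not constant. Hence $\lambda_v\ge1/(2g-2)$, and Theorem A gives $\beta(\Gamma)<8(g-1)/r$.
\end{Remark}

\begin{Remark}
We used that traces are algebraic, but not that they are integral or totally real. So Theorem A holds for every lattice with algebraic traces, with the $\lambda_v$ taken over the real places at which the quaternion algebra splits. One would like to count complex and finite places as well, and to let an exponent $\lambda_v>1$ contribute its full value. The first of these requires a version of Theorem B over other local fields.
\end{Remark}

\begin{thebibliography}{99}
\bibitem{AMS} H. Abels, G. A. Margulis and G. A. Soifer, \emph{Semigroups containing proximal linear maps}, Israel J. Math. 91 (1995).
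\bibitem{BCDT} M. Belolipetsky, G. Cosac, C. D\'oria and G. Teixeira Paula, \emph{On multiplicities in length spectra of semi-arithmetic hyperbolic surfaces}, arXiv:2507.00211.
\bibitem{BL} Y. Benoist and F. Labourie, \emph{Sur les diff\'eomorphismes d'Anosov affines \`a feuilletages stable et instable diff\'erentiables}, Invent. Math. 111 (1993).
\bibitem{BQ} Y. Benoist and J.-F. Quint, \emph{Central limit theorem for linear groups}, Ann. Probab. 44 (2016).
\bibitem{Bog} N. Bogachev, \emph{Proof of the positive trace gap conjecture}, arXiv:2609.29033.
\bibitem{BS} E. Bogomolny and C. Schmit, \emph{Multiplicities of periodic orbit lengths for non-arithmetic models}, J. Phys. A 37 (2004).
\bibitem{BM} I. Bouw and M. M\"oller, \emph{Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. 172 (2010); arXiv:math/0511738.
\bibitem{CW} P. Cohen and J. Wolfart, \emph{Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. 56 (1990).
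\bibitem{GL} S. Geninska and E. Leuzinger, \emph{A geometric characterization of arithmetic Fuchsian groups}, Duke Math. J. 142 (2008).
\bibitem{Hao} Y. Hao, \emph{On trace set of hyperbolic surfaces and a conjecture of Sarnak and Schmutz}, preprint, 2024.
\bibitem{Hoc} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).
\bibitem{HS} M. Hochman and B. Solomyak, \emph{On the dimension of Furstenberg measure for $\SL_2(\R)$ random matrix products}, Invent. Math. 210 (2017).
\bibitem{Kuc} R. A. Kucharczyk, \emph{Modular embeddings and rigidity for Fuchsian groups}, arXiv:1408.3024.
\bibitem{LL} F. Ledrappier and P. Lessa, \emph{Exact dimension of Furstenberg measures}, arXiv:2105.11712.
\bibitem{LS} W. Luo and P. Sarnak, \emph{Number variance for arithmetic hyperbolic surfaces}, Comm. Math. Phys. 161 (1994).
\bibitem{Orp} T. Orponen, \emph{On the projections of Ahlfors regular sets in the plane}, arXiv:2410.06872.
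\bibitem{Rap} A. Rapaport, \emph{Dimension of diagonal self-affine sets and measures via non-conformal partitions}, arXiv:2309.03985.
\bibitem{SW} P. Schmutz Schaller and J. Wolfart, \emph{Semi-arithmetic Fuchsian groups and modular embeddings}, J. London Math. Soc. 61 (2000).
\bibitem{Wu} M. Wu, \emph{Projection theorems with countably many exceptions and applications to the exact overlaps conjecture}, arXiv:2503.21923.
\bibitem{Zue} A. Zuevsky, \emph{Exponential growth of mean multiplicities in length spectra of semi-arithmetic surfaces of arbitrary arithmetic dimension}, arXiv:2608.17604.
\end{thebibliography}
\end{document}
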